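\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\ee{\varepsilon}
\def\ri{{\rm i}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Positive Entropy from Border Collisions\\
in Area-Preserving, Piecewise-Linear Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the piecewise-linear standard map has positive metric entropy
with respect to area for every value of its parameter outside a set of Hausdorff dimension zero.
This covers the near-integrable range, and the whole range in which
chaos has to coexist with an elliptic fixed point.
The chaos is created where invariant ellipses collide with a switching manifold.
For an arbitrary continuous, piecewise-linear kick, and again outside a parameter set of dimension zero,
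we show that every elliptic island with a simple contact is accumulated by
sets of positive area on which the Lyapunov exponent is positive.
We also prove that along almost every orbit the derivative grows
either exponentially or at most quasi-polynomially.
\end{abstract}

{\bf
A switching manifold can turn regular motion into chaos.
For dissipative maps this is usually proved by trapping orbits in a region
where they are all stretched.
Area-preserving maps have no attractors, and their chaotic orbits
wander among regular islands where earlier stretching may be undone.
It is therefore hard to show that the chaos seen in simulations occupies any area at all.
We show that for piecewise-linear standard maps stretching is very rarely undone,
except at an extremely thin set of parameter values,
and that the collision of an island with a switching manifold supplies
enough stretching to produce chaos of positive area.
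}

\section{Introduction}
\label{sec:INTRO}

A central question about piecewise-smooth, continuous maps is when the collision of
a regular invariant set with a switching manifold creates chaos.
Simpson and Meiss \cite{SiMe09} studied a fixed point with multiplier $-1$.
They showed that the two-cycle born from it soon reaches the switching manifold,
and in one dimension they determined when chaos results.
Their analysis leaves open the dynamics that uses both sides of the manifold in higher dimensions,
as well as the case of multipliers $e^{\pm\ri\alpha}$, where the colliding set is an invariant circle.
Here we treat the collision of such a circle in area-preserving maps of two variables,
and ask for chaos on a set of positive area.

Proofs of chaos in piecewise-linear maps usually rest on an invariant expanding cone,
as for the Lozi attractor \cite{Mi80} and in the theory of robust chaos \cite{BaYo98,GhSi24}.
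An elliptic island rules out a global cone.
The problem then becomes the {\em positive entropy problem} of conservative dynamics:
does a given map have a positive Lyapunov exponent on a set of positive area?
For the smooth standard map Sinai conjectured that this holds at every positive parameter value.
Berger and Turaev \cite{BeTu19} obtained positive entropy after a small perturbation of the map,
and the unperturbed map has recently been treated for all sufficiently large parameter values \cite{Op26,Sl26}.

The piecewise-linear standard map, in which the sine is replaced by a tent function,
was introduced by Wojtkowski as a model for this problem \cite{Wo81,Wo82}.
He proved hyperbolicity for large parameter values, where there is a cone.
He also found a chaotic region of positive area for a sequence of special values tending to zero,
at which the region is bounded by invariant polygonal curves.
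Bullett \cite{Bu86} analysed the invariant circles of the family.
Related examples of coexistence are given in \cite{De84,Li04}.
The published proofs known to us need either a cone or a special parameter value.

We prove positive entropy for all parameter values outside a set of Hausdorff dimension zero.
The proof has two parts.
The first turns growth over a finite time into a positive exponent.
It follows a strategy from the theory of Schr\"odinger cocycles,
in which cancellations between transfer matrices are excluded scale by scale \cite{GoSc01,Kr11}
with the help of an eigenvalue count of Wegner type \cite{We81}.
In that theory the potential does not depend on the parameter.
Here it does, because the orbit moves, and this is the main difficulty.
The second part finds the required growth near the boundary of an island.
It uses the rotational itineraries of \cite{SiMe09b} and a rigorous form of
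Chirikov's picture of a separatrix layer \cite{Ch79}.

The maps and their islands are described in \S\ref{sec:FORM}.
The result for the piecewise-linear standard map is stated in \S\ref{sec:TWO}.
In \S\ref{sec:GEN} we state two theorems for general kicks and deduce it from them.
Conclusions are given in \S\ref{sec:CONC} and the remaining proofs in the appendices.

\section{Formulation and setup}
\label{sec:FORM}

Let $g:\mathbb{R}/\mathbb{Z}\to\mathbb{R}$ be continuous, non-constant and piecewise-linear.
Its finitely many break points divide the circle into {\em pieces}.
For $k\in\mathbb{R}$ consider the area-preserving homeomorphism
\begin{equation}
f_k(x,y)=\big(x+y+kg(x),\;y+kg(x)\big)
\label{eq:map}
\end{equation}
of $\mathbb{R}^2/\mathbb{Z}^2$.
Its switching manifolds are the vertical circles over the break points.
Orbits obey $x_{n+1}-2x_n+x_{n-1}=kg(x_n)$, and tangent vectors obey
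\begin{equation}
\psi_{n+1}-2\psi_n+\psi_{n-1}=kw_n\psi_n \;,
\label{eq:jacobi}
\end{equation}
with $w_n=g'(x_n)$. The Lyapunov exponent
$\chi=\lim\frac1n\log\|Df_k^n\|$ exists almost everywhere.
The derivative is piecewise constant and the singular set is a finite union of circles,
so the theory of Katok and Strelcyn \cite{KaSt86} applies.
It gives Pesin's formula $h(f_k)=\int\chi$ for the metric entropy with respect to area.
We use this formula only to express our results in terms of entropy.

We call a set of parameter values {\em negligible} if it has Hausdorff dimension zero.
Countable unions of negligible sets are negligible.
If $X_n$ is covered by $M_n$ intervals of length $r_n$, and $\sum M_nr_n^{u}<\infty$ for every $u>0$,
then the set of points lying in infinitely many $X_n$ is negligible.
Throughout, $C$ denotes a constant whose value may change, and $a\asymp b$ means $1/C\le a/b\le C$.

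Suppose an orbit of period $n_*$ avoids the switching manifolds and is {\em elliptic},
that is, $|\tr Df_k^{n_*}|<2$ on it.
Near one of its points $f_k^{n_*}$ is an affine map $F$ with a family of invariant ellipses.
The {\em island} is the largest of the filled ellipses whose iterates stay over the same closed pieces as the periodic orbit.
A {\em contact} is a point at which one of its $n_*$ iterates touches a switching manifold.
The island is {\em simple} if
\begin{enumerate}[label=\roman*)]
\item there is exactly one contact, or
\item there are exactly two, they occur at the same iterate at the two ends of a piece,
and $g$ has the same slope on the two adjacent pieces.
\end{enumerate}
For a simple island, start the orbit at the iterate that makes contact.
Choose an affine complex coordinate $z$ in which the island is $|z|\le1$
and a contact lies on the switching line $\re z=1$.
In case (i), near the island $f_k^{n_*}$ is
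\begin{equation}
z\mapsto e^{\ri\alpha}\big(z+\ri c\,(\re z-1)_+\big) \;,
\label{eq:nf}
\end{equation}
where $u_+=\max(u,0)$.
In case (ii) the bracket has the further term $-\ri c\,(-\re z-1)_+$.
After replacing $z$ by $\bar z$ if necessary, $c>0$.
The map (\ref{eq:nf}) is the border-collision normal form \cite{NuYo92}
with both determinants equal to one and an elliptic fixed point.

The traces of its two pieces are $2\cos\alpha$ and $2\cos\alpha-c\sin\alpha$.
They are polynomials in $k$ determined by the slopes of $g$ along the periodic orbit
and the slope beyond the contact.
We call these slopes, together with the number of contacts, the {\em type} of the island.
There are countably many types.
For each, $\alpha$ and $c$ are analytic in $k$ wherever $|\tr DF|<2$.
Since $\tr DF=2$ at $k=0$, this polynomial is non-constant,
so $d\alpha/dk$ has finitely many zeros.

\section{Kicks with two pieces}
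\label{sec:TWO}

Our main result is the following.

\begin{theorem}~\\
Consider (\ref{eq:map}) and suppose
\begin{enumerate}[label=\roman*)]
\item $g$ has exactly two pieces,
\item $g$ takes both positive and negative values.
\end{enumerate}
Then for every $k\in\mathbb{R}$ outside a set of Hausdorff dimension zero,
$\chi>0$ on a set of positive area. Equivalently, $h(f_k)>0$.
\label{th:main}
\end{theorem}

The piecewise-linear standard map is the case
\[
g(x)=|x|-\tfrac14 \;,\qquad |x|\le\tfrac12 \;.
\]
For $0<k<4$ the fixed point $(-\frac14,0)$ is elliptic.
Its island has two contacts, with $\cos\alpha=1-k/2$ and $c=4\sqrt{k/(4-k)}$.
Thus, for all $k\in(0,4)$ outside a negligible set,
a regular set of positive area coexists with a chaotic set of positive area.
As $k\to0$ the map tends to an integrable twist.

\section{General kicks}
\label{sec:GEN}

Now let $g$ have any number of pieces. The next theorem locates the chaos.

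\begin{theorem}~\\
For every $k$ outside a negligible set, each neighbourhood of the boundary of
each simple island of $f_k$ contains a set of positive area on which $\chi>0$.
\label{th:island}
\end{theorem}

It depends on a gap in the possible growth rates of the derivative.

\begin{theorem}~\\
For every $k$ outside a negligible set there is a constant $C$ such that
\begin{enumerate}[label=\arabic*)]
\item for all $n\ge2$,
\[
0\le\frac1n\int\log\|Df_k^n\|-h(f_k)\le\frac{C\log^3n}{n} \;,
\]
\item for all $n\ge1$ and $D\ge0$,
\begin{equation}
{\rm area}\big\{\chi=0,\ \|Df_k^n\|\ge e^D\big\}\le Cn\exp\big(-\tfrac12D^{1/3}\big) \;.
\label{eq:gap}
\end{equation}
\end{enumerate}
\label{th:gap}
\end{theorem}

By (\ref{eq:gap}) and the Borel--Cantelli lemma, almost every point has either $\chi>0$ or
$\log\|Df_k^n\|=O(\log^3n)$.
Theorem \ref{th:gap} is proved in Appendix \ref{sec:GAP}.
Piecewise linearity enters through the fact that the coefficients $w_n$ in (\ref{eq:jacobi})
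do not change at all until the moving orbit meets a switching manifold.

Theorem \ref{th:island} is proved in Appendix \ref{sec:ISLAND}.
Just outside the island there are resonances of arbitrarily large order $q$.
Each reduces exactly to a discrete pendulum built from one hyperbolic and one elliptic affine map.
In Appendix \ref{sec:LAYER} we show that orbits near its separatrix are stretched on each of
about $q^{1/2}$ successive loops.
They fill an area of at least $\exp(-3q^{1/10})$,
which is far more than (\ref{eq:gap}) allows for points with $\chi=0$.
We never need to follow these orbits after they leave the layer.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $k\ne0$. One slope of $kg$ is positive and the other is negative.
Suppose the negative slope exceeds $-4$.
The zero $x^*$ of $g$ in the interior of that piece gives an elliptic fixed point $(x^*,0)$.
Its island is simple because there is only one other piece, so Theorem \ref{th:island} applies.

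Otherwise $|2+kg'|\ge2$ everywhere, strictly on one piece, and we use the cone argument of \cite{Wo81}.
The solution of (\ref{eq:jacobi}) with $\psi_{-1}=0$, $\psi_0=1$ satisfies
$|\psi_{n+1}|\ge(|2+kw_n|-1)|\psi_n|$ by induction.
Hence $\int\chi\ge\int\log(|2+kg'|-1)>0$.
\end{proof}

\section{Conclusions}
\label{sec:CONC}

In the family (\ref{eq:map}), a simple collision between an invariant ellipse and a switching manifold
creates chaos of positive area, however weak the change of slope,
for all parameter values outside a set of dimension zero.
With the same exception, this settles the positive entropy problem for the piecewise-linear standard map.

We have not shown that the exceptional set in Theorem \ref{th:main} is $\{0\}$,
and the method does not decide any prescribed value of $k$ in the elliptic range.
It also does not show that the chaotic set and the islands together fill the torus.
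Kicks with more pieces remain open at parameter values for which there is neither a cone nor a simple island.

\appendix

\section{Proof of Theorem \ref{th:gap}}
\label{sec:GAP}

There are five steps. The first four show that, outside a negligible set of parameters,
few orbits carry a tangent vector that grows substantially and then shrinks again.
The fifth deduces the theorem.

We restrict $k$ to a bounded interval. In Steps 1--4 constants depend only on this interval and on $g$.
A {\em word} is a finite sequence $(w_n)_{i\le n<j}$ of slopes of $g$.
For a solution of (\ref{eq:jacobi}) put $\Psi_n=(\psi_{n-1},\psi_n)$,
and let $M_{i,j}\in SL(2,\mathbb{R})$ take $\Psi_i$ to $\Psi_j$.
Along an orbit, $M_{0,n}$ is $Df_k^n$ in the coordinates $(x_{n-1},x_n)$.
We use the Euclidean norm in these coordinates; this choice affects only $C$.

The word has a {\em pulse of height $\Lambda$} at $k$ if some solution satisfies
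\[
\max_{i\le n\le j}|\Psi_n|=1 \;,\qquad |\Psi_i|,|\Psi_j|\le\Lambda^{-1} \;.
\]
For the word of an orbit we say that the {\em window} $[i,j]$ has a pulse.

In orthonormal frames adapted to a nonzero solution, $M_{n,n+1}$ is bounded and triangular,
with diagonal entries $(|\Psi_{n+1}|/|\Psi_n|)^{\pm1}$.
Multiplying these matrices gives, for $0\le j-i\le N$,
\begin{equation}
\|M_{i,j}\|\le CN\max_{i\le l\le j}\frac{|\Psi_i||\Psi_j|}{|\Psi_l|^2} \;.
\label{eq:frame}
\end{equation}

{\bf Step 1:}~~{\em Count the parameters at which a fixed word has a pulse.}

\begin{lemma}
For a word of length at most $N$ and $\Lambda\ge4$, the set of $k$ at which it has a pulse of height $\Lambda$
is covered by $CN^3$ intervals of length $\Lambda^{-2}$.
\label{le:wegner}
\end{lemma}

\begin{proof}
Let $\psi,\psi'$ be pulses at $k,k'$, and put $\nabla\psi=(\psi_n-\psi_{n-1})_{i\le n\le j}$.
Summation by parts shows that both $k\sum w_n\psi_n\psi_n'$ and $k'\sum w_n\psi_n\psi_n'$ equal
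$-\langle\nabla\psi,\nabla\psi'\rangle+O(\Lambda^{-2})$. Therefore
\[
|k-k'|\,|\langle\nabla\psi,\nabla\psi'\rangle|\le C\Lambda^{-2} \;.
\]
Also $|\nabla\psi|^2\ge1/(CN)$, since $|\Psi_n|$ rises from at most $\frac14$ to $1$.
For parameters separated by a sufficiently large multiple of $N^2\Lambda^{-2}$,
the unit vectors $\nabla\psi/|\nabla\psi|$ thus have inner products of modulus less than $1/(N+1)$.
Any $N+2$ of them would have a strictly diagonally dominant Gram matrix,
which is impossible in dimension at most $N+1$. The lemma follows.
\end{proof}

{\bf Step 2:}~~{\em Find windows with a high pulse and moderate transfer matrices.}\\
For large $N$ put
\[
\sigma=\log^{3/2}N \;,\qquad D_N=\sigma^2=\log^3N \;,\qquad
R=\lfloor2\sigma\rfloor \;,\qquad \Lambda_r=e^{r\sigma/2} \;.
\]
For $2\le r<R$, call a window of an orbit {\em $r$-good} if
\begin{enumerate}[label=\roman*)]
\item it has a pulse of height $\Lambda_{r+1}$,
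\item all transfer matrices within it have norm at most $N^2e^{r\sigma}$,
\item throughout it, $x_n$ is at least $N^{-4}$ from the break points.
\end{enumerate}
Suppose an orbit satisfies (iii) on $[0,N]$, and some window in $[0,N]$ has a pulse of height $e^{D_N}$.
We claim that $[0,N]$ contains an $r$-good window for all but at most $2\log_2N$ values of $r$.

For $1\le r\le R$ let $n_r$ be the least length of a window in $[0,N]$ with a pulse of height $\Lambda_r$.
Then $1\le n_1\le\dots\le n_R\le N$, so $n_{r+1}\ge2n_{r-1}$ for at most $2\log_2N$ values of $r$.
Take any other $r$, and a pulse of height $\Lambda_{r+1}$ on a window $[i,j]$ of length $n_{r+1}$.
By minimality, $|\Psi_l|>\Lambda_{r+1}^{-1}$ for $i<l<j$.
The end values are therefore at least $(C\Lambda_{r+1})^{-1}$.

If (ii) fails, then by (\ref{eq:frame}) there are $i'\le l\le j'$ in the window with
\[
\frac{|\Psi_{i'}|}{|\Psi_l|}\cdot\frac{|\Psi_{j'}|}{|\Psi_l|}>\frac NC\,\Lambda_{r-1}\Lambda_{r+1} \;.
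\]
Here $l\ne i,j$, since otherwise the left side is at most $C\Lambda_{r+1}$.
Each factor is then less than $\Lambda_{r+1}$, so each exceeds $\Lambda_{r-1}$.
As $|\Psi_i|,|\Psi_j|<|\Psi_l|$, both $[i,l]$ and $[l,j]$ have pulses of height $\Lambda_{r-1}$.
This gives $n_{r+1}\ge2n_{r-1}$, a contradiction. The claim is proved.

{\bf Step 3:}~~{\em Show that good windows are common for few parameters.}\\
Let $Y_r$ be the set of $k$ for which the points with an $r$-good window in $[0,N]$ have area at least $N^{-2}/4$.
We claim that the part of $Y_r$ in any interval of length $e^{-r\sigma}$
is covered by $N^{16}$ intervals of length $e^{-(r+1)\sigma}$.

Let $G(k)$ be the set of points with an $r$-good window of the form $[0,j]$, $j\le N$.
By invariance of area, $G(k)$ has area at least $N^{-3}/4$ when $k\in Y_r$.
Let $I$ be an interval of length $N^{-8}e^{-r\sigma}$ and let $k,k'\in I$.
Suppose $[0,j]$ is $r$-good for some point at $k$, and let $x_n,x_n'$ be the lifted orbits of this same point at $k,k'$.
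While they lie in the same pieces, $u_n=x_n'-x_n$ satisfies
\[
u_{n+1}-2u_n+u_{n-1}=kw_nu_n+(k'-k)g(x_n') \;,\qquad u_{-1}=u_0=0 \;.
\]
By (ii), $|u_n|\le CN^3e^{r\sigma}|k-k'|<N^{-4}$.
By (iii) and induction, the two orbits have the same word on $[0,j]$.

Thus, for a fixed point and fixed $j$, all $k\in I$ for which $[0,j]$ is $r$-good give a pulse for one and the same word.
Let $k_1,\dots,k_m\in I\cap Y_r$ be separated by more than $\Lambda_{r+1}^{-2}=e^{-(r+1)\sigma}$.
By Lemma \ref{le:wegner}, each point lies in at most $CN^4$ of the sets $G(k_i)$.
Integration gives $m\le CN^7$. Summing over $N^8$ intervals $I$ proves the claim.

{\bf Step 4:}~~{\em Bound the dimension of the exceptional set.}\\
Let $X_N$ be the set of $k$ for which the points having a pulse of height $e^{D_N}$ in some window of $[0,N]$
have area at least $N^{-2}$.
Condition (iii) fails somewhere on $[0,N]$ only on a set of area $O(N^{-3})$.
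By Step 2 and averaging, each $k\in X_N$ belongs to $Y_r$ for all but at most $4\log_2N$ values of $r$.

Fix these exceptional values of $r$, in one of at most $2^R$ ways.
Start with $Ce^{2\sigma}$ intervals of length $e^{-2\sigma}$, and refine for $r=2,\dots,R-1$.
Use Step 3 when $r$ is not exceptional, and subdivide when it is.
This covers $X_N$ by
\[
2^R\,Ce^{2\sigma}N^{16R}(2e^\sigma)^{4\log_2N}\le\exp(C\log^{5/2}N)
\]
intervals of length $e^{-R\sigma}\le\exp(-\log^3N)$.
Hence the set of $k$ lying in infinitely many $X_N$ is negligible.

{\bf Step 5:}~~{\em Deduce the two estimates.}\\
Fix $k$ outside this set.
Let $N$ be large and consider an orbit with no pulse of height $e^{D_N}$ within $[0,N]$.
We claim that
\begin{equation}
\log\|M_{i,j}\|\ge\log\|M_{i,l}\|+\log\|M_{l,j}\|-3D_N
\qquad(0\le i\le l\le j\le N) \;.
\label{eq:add}
\end{equation}
If $\|M_{i,l}\|\le e^{D_N}$, this follows from $\|M_{i,l}^{-1}\|=\|M_{i,l}\|$.
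Otherwise take a solution with $|\Psi_l|=1$ and $|\Psi_i|=1/\|M_{i,l}\|$.
Since there is no pulse, $|\Psi_n|>e^{-D_N}$ for $l\le n\le j$.
So (\ref{eq:frame}) gives $\|M_{l,j}\|\le CNe^{2D_N}|\Psi_j|$,
while $\|M_{i,j}\|\ge\|M_{i,l}\||\Psi_j|$. This proves (\ref{eq:add}).

For an invariant set $Z$ put $a_n=\int_Z\log\|M_{0,n}\|$.
The points excluded above have area less than $N^{-2}$, and $\log\|M_{0,n}\|\le Cn$.
Hence $2a_n-CD_{2n}\le a_{2n}\le2a_n$. Summing over the scales $2^jn$ gives
\begin{equation}
0\le a_n-n\int_Z\chi\le CD_n \;.
\label{eq:rate}
\end{equation}
When $Z$ is the torus, this is part (1).

For part (2) let $Z=\{\chi=0\}$, let $W$ be the set in (\ref{eq:gap}), and put
$N=\lfloor\exp(\frac12D^{1/3})\rfloor$, so that $D\ge8D_N$.
We may assume that $N$ is large and $N\ge n$.
Let $\nu$ count the visits of an orbit to $W$ at the times $in$, $0\le i<\lfloor N/n\rfloor$.
Applying (\ref{eq:add}) at both ends of each corresponding block of length $n$ gives
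$\log\|M_{0,N}\|\ge\nu(D-6D_N)\ge\nu D_N$, outside a set of area less than $N^{-2}$.
By (\ref{eq:rate}),
\[
\lfloor N/n\rfloor\,{\rm area}(W)=\int_Z\nu\le\frac{a_N}{D_N}+\frac1N\le C \;,
\]
which proves (\ref{eq:gap}).
\qed

\section{Stretching in a separatrix layer}
\label{sec:LAYER}

Here we study the model to which each resonance will be reduced.
All constants in this appendix are absolute.
Let $0<\lambda,\omega\le\eta$, $\mu>0$ and $\rho_H,\rho_E\in\mathbb{R}$. Put
\begin{gather*}
A=2\cosh\lambda-2 \;,\quad B=2-2\cos\omega \;,\quad
a=2\tanh\tfrac\lambda2 \;,\quad b=2\tan\tfrac\omega2 \;,\\
d_H=\mu/A \;,\quad d_E=\mu/B \;,\quad d=d_H+d_E \;,\quad \kappa=A+B \;.
\end{gather*}
For $P=(\xi_0,\xi_1)\in\mathbb{R}^2$ write $s=\frac12(\xi_0+\xi_1)$ and $v=\xi_1-\xi_0$. Define
\begin{align*}
HP&=(\xi_1,\,2\xi_1-\xi_0+\mu+A\xi_1) \;, & \iota_HP&=(-2d_H-\xi_1,\,-2d_H-\xi_0) \;,\\
EP&=(\xi_1,\,2\xi_1-\xi_0+\mu-B\xi_1) \;, & \iota_EP&=(2d_E-\xi_1,\,2d_E-\xi_0) \;.
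\end{align*}
The maps $H$ and $E$ are the time-one maps of affine flows, which are reversed by $\iota_H$ and $\iota_E$.
The flow $H^\tau$ multiplies
\[
U=v+a(d_H+s) \quad\text{and}\quad V=v-a(d_H+s)
\]
by $e^{\lambda\tau}$ and $e^{-\lambda\tau}$, and $\iota_H$ exchanges $U$ and $V$.
In the coordinates
\[
b(s-d_E)=R\sin\psi \;,\qquad v=R\cos\psi \;,
\]
the flow $E^\tau$ adds $\omega\tau$ to $\psi$, and $\iota_E$ changes the sign of $\psi$.

Let $\cC=\{\xi_0\le0\le\xi_1,\ v>0\}$. A {\em loop} is a triple $P,P',P''\in\cC$ with
\begin{equation}
P'=\iota_EE^tP \;,\qquad P''=H^{t'}\iota_HP' \;,\qquad
t\in\rho_E+\mathbb{Z} \;,\quad t'\in\rho_H+\mathbb{Z} \;.
\label{eq:loop}
\end{equation}
Its two {\em passages} are the flow segments from $P$ to $E^tP$ and from $\iota_HP'$ to $P''$.
In a {\em chain} each loop starts where the previous one ends. Finally put
\[
m_t=b\tan\tfrac{\omega t}2-a \;,\qquad
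m_*=\min\{|m_t| : t\in\rho_E+\mathbb{Z},\ |\omega t|<\pi\} \;.
\]
The number $m_*$ measures the splitting of the separatrix.

\begin{lemma}
There are $c_0,C>0$ such that the following holds if $\eta$ is sufficiently small and $m_*>0$.
Put $L=\lfloor c_0/\eta\rfloor$.
There is an open set $W\subset\cC$ of area at least $c_0d_H^2m_*^2$,
each point of which is the middle point of a chain of $2L$ loops such that
\begin{enumerate}[label=\arabic*)]
\item in each loop, $-1\le t\le\pi/\omega$ and $c_0/\eta\le t'\le C/m_*$,
\item on each passage, prolonged by time $\eta^{-3/4}$ at both ends,
$|s|\le Cd$, $0<v\le C\eta d$ and $|dv/d\tau|\le C\eta v$,
\item for $n\le L$, the composition of the affine maps of the first $n$ loops after the middle point
has linear part of norm at least $3^n/2$.
\end{enumerate}
\label{le:layer}
\end{lemma}

\begin{proof}
Rescale so that $d_H=1$.
The increasing function $m_t$ has a zero $t_0>0$, and the addition formula for the tangent gives
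$m_{t_0\pm1}=\pm(a^2+b^2)/(2\mp a)$.
Since $\sin\omega t_0=2ab/(a^2+b^2)$, we obtain
\begin{equation}
|m_t|\le a^2+b^2 \;,\qquad |m_t\sin\omega t|\le C\eta b
\qquad(|t-t_0|\le1) \;.
\label{eq:msmall}
\end{equation}
In particular $m_*\le C\eta^2$.
Let $K$ be a large constant, fixed before $\eta$. Constants in Steps 1--3 are independent of $K$. Put
\[
Q=UV \;,\qquad V_0=m_*/K \;,\qquad Q_0=V_0(V_0+2a) \;.
\]
The {\em layer} is the part of $\cC$ where $Q_0/4\le Q\le4Q_0$.
On $\cC$ we have $|s|\le v/2$. Since $Q=v^2-a^2(1+s)^2=V(V+2a(1+s))$, in the layer
\begin{equation}
a/2\le v\le C\eta \;,\qquad v\le U\le2v \;,\qquad V\asymp V_0 \;.
\label{eq:layer}
\end{equation}

{\bf Step 1:}~~{\em Construct the passages.}\\
Let $P$ lie in the layer, with angle $\psi\in(-\frac\pi2,\frac\pi2)$.
As $d_E=A/B$, we have $\omega|\tan\psi|\le C(A/v+\omega^2)\le C\eta$.
So $\psi$ is at least $\omega/(C\eta)$ from $\pm\frac\pi2$.
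On the ellipse through $P$, the coordinates $\xi_0$ and $\xi_1$ are the values at
$\psi-\frac\omega2$ and $\psi+\frac\omega2$ of a function $d_E+R'\sin(\cdot)$ with $R'>0$.
This function has a zero $\psi_0<0$ within $\frac\omega2$ of $\psi$,
and all angles within $\frac\omega2$ of $\psi_0$ give points of $\cC$.
Choose $t\in\rho_E+\mathbb{Z}$ so that $\psi'=-\psi-\omega t$ is such an angle.
Then $P'\in\cC$, $t\ge-1$, $\omega(t+1)<\pi$ and $v'=v(1+O(\eta))$.
On the prolonged passage the angle stays at least $\omega/(2C\eta)$ from $\pm\frac\pi2$.
Together with $R\le C\eta d$ and $ds/d\tau=\omega v/b$, this gives (2) for the passage.

Next let $P'$ be any point of the layer.
Along $H^\tau\iota_HP'$ we have $U,V>0$, and $\xi_0$ increases from $-\infty$ to $\infty$,
with $\xi_1(\tau)=\xi_0(\tau+1)$.
So there is $t'\in\rho_H+\mathbb{Z}$ with $P''\in\cC$, and $Q''=Q'$.
On this passage $v=(U+V)/2$ is convex in $\tau$, hence at most $C\eta$, and $|dv/d\tau|\le\lambda v$.
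Also $s$ moves from $-2+O(\eta)$ to $O(\eta)$ at speed $\lambda v/a$.
This gives (2) and $t'\ge1/(C\eta)$. Moreover
\[
1+s''=\frac{\sinh\lambda t'}{a}V'-e^{-\lambda t'}(1+s') \;,\qquad e^{-\lambda t'}=V'/U'' \;,
\]
so that
\begin{equation}
t'\le\frac{\sinh\lambda t'}{a}\asymp\frac1{V_0} \;,\qquad ae^{-\lambda t'}\le CV_0 \;.
\label{eq:Htime}
\end{equation}

{\bf Step 2:}~~{\em Show that $Q$ changes slowly.}\\
For any point of the plane and any $|\omega\tau|<\pi$, the reflection $\iota_EE^\tau$
changes $v$ by $b\tan(\omega\tau/2)$ times the change in $s$. Hence its increments satisfy
\begin{equation}
\Delta V=m_\tau\,\Delta s \;.
\label{eq:refl}
\end{equation}
Let $P$ lie in the layer and let $P'=\iota_EE^tP$ be as in Step 1.
Put $\Sigma_0=|\xi_0|+|\xi_0'|$ and $\Sigma_1=\xi_1+\xi_1'$. The function
\[
v^2+B\xi_0\xi_1-2As=(1+A/4)Q+A+\kappa\xi_0\xi_1
\]
is invariant under $E^\tau$ and $\iota_E$. Therefore
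\begin{equation}
|Q'-Q|\le2\kappa v\min(\Sigma_0,\Sigma_1) \;,\qquad
|V'|\le4V+4\kappa\min(\Sigma_0,\Sigma_1) \;.
\label{eq:dQ}
\end{equation}
The reflection $\iota_EE^{t-1}$ takes $P$ to $EP'$ and $P'$ to $EP$.
Likewise $\iota_EE^{t+1}$ takes $P$ to $E^{-1}P'$ and $P'$ to $E^{-1}P$.
Comparing $E^{\pm1}$ with $H^{\pm1}$ gives
\[
V(EP)=e^{-\lambda}V-(1-\tfrac a2)\kappa\xi_1 \;,\qquad
V(E^{-1}P)=e^{\lambda}V+(1+\tfrac a2)\kappa\xi_0 \;.
\]
Apply (\ref{eq:refl}) with $\tau=t\mp1$ to both $P$ and $P'$, and add. The result is
\begin{align*}
-(1-e^{-\lambda})(V+V')-(1-\tfrac a2)\kappa\Sigma_1&=2v\,m_{t-1}(1+O(\eta)) \;,\\
(e^{\lambda}-1)(V+V')-(1+\tfrac a2)\kappa\Sigma_0&=-2v\,m_{t+1}(1+O(\eta)) \;.
\end{align*}
Using (\ref{eq:dQ}) to absorb $V'$, and $\lambda\le Cv$, we find
\begin{equation}
\begin{split}
\kappa\Sigma_1&=-2v\,m_{t-1}(1+O(\eta))+O(vm_*/K) \;,\\
\kappa\Sigma_0&=2v\,m_{t+1}(1+O(\eta))+O(vm_*/K) \;.
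\end{split}
\label{eq:Sigma}
\end{equation}
The left sides are non-negative and $|m_{t\pm1}|\ge m_*$.
For large $K$ it follows that $m_{t-1}<0<m_{t+1}$.
So $|t-t_0|<1$, and $m_*$ is one of $|m_{t-1}|$, $|m_t|$, $|m_{t+1}|$.

In the first and third cases, (\ref{eq:dQ}) and (\ref{eq:Sigma}) give $|Q'-Q|\le Cv^2m_*$.
In the second case the same bound follows from (\ref{eq:refl}), since
\[
Q'-Q=\big(U'm_t+V(m_t+2a)\big)(s'-s) \;,\qquad |s'-s|\le2v \;.
\]
By (\ref{eq:layer}), in every case
\begin{equation}
|Q'-Q|\le CK\eta\,Q \;.
\label{eq:slow}
\end{equation}

{\bf Step 3:}~~{\em Find an expanding cone.}\\
Write tangent vectors as $(\delta s,\delta V)$.
The linear parts of the two maps in (\ref{eq:loop}) are
\begin{align}
\delta s'&=-\delta s+\frac{\sin\omega t}{b}(m_t\,\delta s-\delta V) \;, &
\delta V'&=\delta V+m_t(\delta s'-\delta s) \;,
\label{eq:dE}\\
\delta s''&=\frac{\sinh\lambda t'}{a}\delta V'-e^{-\lambda t'}\delta s' \;, &
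\delta V''&=e^{-\lambda t'}(\delta V'+2a\,\delta s') \;.
\label{eq:dH}
\end{align}
Consider a loop in the layer and a vector in the cone $|\delta V|\le\frac12m_*|\delta s|$.
By (\ref{eq:msmall}) and (\ref{eq:dE}), $\delta s'=-\delta s(1+O(\eta))$ and
$|\delta V'|\ge|m_t||\delta s|\ge KV_0|\delta s|$.
For large $K$, (\ref{eq:Htime}) and (\ref{eq:dH}) then give
\[
|\delta s''|\ge\frac{|\delta V'|}{CV_0}\ge3|\delta s| \;,\qquad
|\delta V''|\le2|\delta V'|\le2CV_0|\delta s''|\le\tfrac12m_*|\delta s''| \;.
\]
So the cone is preserved and $|\delta s|$ is at least tripled.

To finish, fix $K$ and let $W$ be the interior of $\cC\cap\{Q_0<Q<2Q_0\}$.
The set $\cC$ meets each of these hyperbolas in a flow segment of duration one,
so $W$ has area $\lambda Q_0/(2a)\ge V_0^2/2$.
By (\ref{eq:slow}), if $c_0$ is small, Step 1 can be repeated for $L$ loops without leaving the layer.
Both maps in (\ref{eq:loop}) are involutions, so performing the two constructions in the opposite order
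gives $L$ preceding loops.
Parts (1) and (2) follow from Step 1, and part (3) from Step 3 applied to the vector $(1,0)$.
\end{proof}

\section{Proof of Theorem \ref{th:island}}
\label{sec:ISLAND}

The proof has five steps.
The first three choose a resonance and reduce the solutions with prescribed itineraries to the model of Appendix \ref{sec:LAYER}.
The fourth shows that these solutions are admissible, that is, are true orbits.
The fifth bounds the splitting from below and applies Theorem \ref{th:gap}.

By \S\ref{sec:FORM} it suffices to treat one type of island, and one compact interval of parameters
on which $|\tr DF|<2$ and $d\alpha/dk\ne0$.
After removing countably many $k$, we may assume that $\alpha/\pi$ is irrational.
Put $\nu=2\pi$ if there is one contact and $\nu=\pi$ if there are two.

{\bf Step 1:}~~{\em Choose a resonance and pass to a rotating frame.}\\
Let $p_i/q_i>\alpha/\nu$ be a continued fraction convergent of $\alpha/\nu$, and set
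$p=2p_i-p_{i-1}$, $q=2q_i-q_{i-1}$.
Then $p$ and $q$ are coprime, $q_i<q<2q_i$, and $1/(2q_i)<p-q\alpha/\nu<3/q_i$.
So there are arbitrarily large $q$ for which
\[
\Theta=\nu/q \;,\qquad \delta=p\Theta-\alpha \;,\qquad \hat\delta=q^2\delta
\quad\text{satisfy}\quad \nu/2\le\hat\delta\le6\nu \;.
\]
Put $\ee=q^{-1/3}$, $\zeta_n=e^{-\ri np\Theta}z_n$, and
\[
\sigma_j(\zeta)=\ee^{-4}\big(\re(e^{-\ri j\Theta}\zeta)-1\big) \;,\qquad j\in\mathbb{Z} \;.
\]
We call $\{\sigma_j=0\}$ {\em line $j$}, and say that it is {\em active} at time $n$ if $np+j\equiv0\pmod q$.
Near the unit circle the normal form becomes $\zeta_{n+1}=e^{-\ri\delta}\zeta_n^+$, where
\begin{equation}
\zeta_n^+=\zeta_n+\ri c\,\ee^4e^{\ri j\Theta}\sigma_j(\zeta_n)
\label{eq:shear}
\end{equation}
if an active line $j$ has $\sigma_j(\zeta_n)>0$, and $\zeta_n^+=\zeta_n$ otherwise.
The shear (\ref{eq:shear}) preserves $\sigma_j$.

Let $J$ be an interval of $\ell<q$ integers with midpoint $\bar\jmath$.
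The {\em $J$-system} applies (\ref{eq:shear}) exactly when a line $j\in J$ is active, whatever the sign of $\sigma_j$.
It is affine, area-preserving and $q$-periodic in time. It has two symmetries.
\begin{enumerate}[label=\roman*)]
\item Multiplication by $e^{\ri\Theta}$, with a shift of time,
takes solutions of the $J$-system to solutions of the $(J+1)$-system.
\item If $n_0p+2\bar\jmath\equiv0\pmod q$ and $\zeta_n$ is a solution, then so is
$e^{2\ri\bar\jmath\Theta}\,\overline{\zeta^+_{n_0-n}}$.
This reversal exchanges the values of $\sigma_j$ and $\sigma_{2\bar\jmath-j}$ at their active times.
It has determinant $-1$ on the plane of solutions.
\end{enumerate}

{\bf Step 2:}~~{\em Estimate the $J$-systems.}\\
Introduce coordinates $(Y,X)$, and numbers $\varphi_j$, $\theta$, $\gamma$, by
\[
\zeta=e^{\ri\bar\jmath\Theta}(1+\ee^4X+\ri\ee^2Y) \;,\quad
\varphi_j=\ee\nu(j-\bar\jmath) \;,\quad \theta=\tfrac12\ee\nu\ell \;,\quad \gamma=2c\theta/\nu \;.
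\]
We take $\theta\asymp1$. Error terms for affine maps refer to their coefficients.
A bounded change of $\bar\jmath$ changes the coordinates by $O(\ee)$. For bounded $\varphi_j$,
\begin{equation}
\sigma_j=X+\varphi_jY-\tfrac12\varphi_j^2+O(\ee^4) \;.
\label{eq:sigma}
\end{equation}
Each of the $q$ rotations in a period changes $(Y,X)$ by $\ee^4\hat\delta(-1,Y)+O(\ee^8)$.
Each of the $\ell$ shears changes it by $c\ee^2\sigma_j\cdot(1,-\varphi_j)+O(\ee^6)$.
These increments have total size $O(\ee)$.
So the evolution over any time up to $q$ is the identity plus $O(\ee)$,
and over a full period it is the identity plus the sum of the increments plus $O(\ee^2)$.
Since $\sum_J\varphi_j=0$ and $\sum_J\varphi_j^2=\ell\theta^2/3+O(\ee)$,
the period map from any starting time is
\begin{equation}
(Y,X)\mapsto(Y,X)+\ee\Big(\gamma\big(X-\tfrac12\theta^2\big)-\Gamma,\ \Gamma Y\Big)+O(\ee^2) \;,
\qquad \Gamma=\hat\delta-\frac{2c\theta^3}{3\nu} \;.
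\label{eq:period}
\end{equation}
Its linear part $T=T_\ell$ has determinant one, so
\begin{equation}
\tr T_\ell-2=-\det(T_\ell-I)=\ee^2\gamma\Gamma+O(\ee^3) \;.
\label{eq:trace}
\end{equation}

The derivation of (\ref{eq:trace}) also holds for bounded complex $\hat\delta$ and $c$.
By Cauchy's estimate, the derivatives of $\tr T_\ell$ in $\hat\delta$ and $c$ are
$\ee^2\gamma+O(\ee^3)$ and $O(\ee^2)$.
Since $d\hat\delta/dk=-q^2\,d\alpha/dk$, we have $|d\tr T_\ell/dk|\ge1$ on the interval where
$\nu/2\le\hat\delta\le6\nu$.
For given $q$, the parameters at which $|\tr T_\ell-2|<\exp(-q^{1/20})$ for some such $p$ and $\ell$
therefore lie in $Cq^2$ intervals of length $2\exp(-q^{1/20})$.
We remove the negligible set of $k$ for which this happens for infinitely many $q$.

The function $\Gamma$ of $\theta$ decreases through a simple positive zero.
By (\ref{eq:trace}) we can fix $\ell$ so that $\Gamma=O(\ee)$ and
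\begin{equation}
\tr T_\ell=2+A \;,\quad \tr T_{\ell+1}=2-B \;,\qquad
\exp(-q^{1/20})\le A,B\le C\ee^3 \;.
\label{eq:AB}
\end{equation}
This defines $\lambda,\omega\le\eta$, where $\eta$ is a fixed multiple of $\ee^{3/2}$.
Intervals of $\ell$ and $\ell+1$ integers give {\em $H$-systems} and {\em $E$-systems} respectively.
Each has a unique $q$-periodic solution.
This solution is fixed by the reversal, so $Y$ takes opposite values at $\zeta_n$ and $\zeta^+_{n_0-n}$.
As it moves by only $O(\ee)(1+|X|+|Y|)$ in a period, $Y$ is of that size.
By (\ref{eq:period}), so is $X-\frac12\theta^2$. Hence on the periodic solution
\begin{equation}
(Y,X)=(0,\tfrac12\theta^2)+O(\ee) \quad\text{at all times.}
\label{eq:position}
\end{equation}

For a line within a bounded distance of the upper end of $J$ we call $\sigma_j$ its {\em oriented coordinate}.
Near the lower end we use $-\sigma_j$.
By (\ref{eq:sigma}) and (\ref{eq:period}), the linear part $e$ of an oriented coordinate satisfies
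\begin{equation}
e=(\theta,\pm1)+O(\ee) \;,\qquad e(T-I)=\ee\gamma\theta\,(0,1)+O(\ee^2) \;,
\label{eq:e}
\end{equation}
with the plus sign at the upper end.
Consequently, if a solution $u$ of the linearized system has $e(u)=u_0$ and $e(u)=u_1$ at two successive active times,
then between these times
\begin{equation}
u=(u_0/\theta,\,0)+O\big(\ee|u_0|+\ee^{-1}|u_1-u_0|\big) \;.
\label{eq:vector}
\end{equation}

{\bf Step 3:}~~{\em Reduce exactly to the model.}\\
We follow the sequence of intervals
\begin{equation}
\dots,\ [0,\ell-1],\ [0,\ell],\ [1,\ell],\ [1,\ell+1],\ \dots
\label{eq:sequence}
\end{equation}
in which lines are alternately added at the upper end and deleted at the lower end.
Each interval has a {\em first line}, whose addition or deletion creates it,
and a {\em second line}, whose deletion or addition ends it.
The reversal exchanges these two lines.

Consider two adjacent systems, differing in line $j$.
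Let $\xi_m$ be the value of $\sigma_j$ at its $m$th active time.
We claim that, however we switch between the two systems,
\begin{equation}
\xi_{m+1}-2\xi_m+\xi_{m-1}=
\begin{cases}
\mu+A\xi_m & \text{if shear $j$ is omitted at that time,}\\
\mu-B\xi_m & \text{if it is applied.}
\end{cases}
\label{eq:scalar}
\end{equation}
Indeed, for the period map $\Phi$ of the $H$-system, the Cayley--Hamilton theorem gives
$\sigma_j\circ\Phi+\sigma_j\circ\Phi^{-1}=(2+A)\sigma_j+\mu$ for a constant $\mu$.
The shear preserves $\sigma_j$, so its use at the previous active time has no effect on this relation.
Its use at the present time adds a fixed multiple of $\xi_m$ to $\xi_{m+1}$,
and the trace of the $E$-system identifies the multiple.
By the symmetries, $\mu$ is the same at every switch.
By (\ref{eq:e}), the pair $(\xi_m,\xi_{m+1})$ is a system of affine coordinates between the two active times.
The linear part of the change from $\zeta$ to these coordinates has norm at most $q^C$, as does its inverse.

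With $d_H=\mu/A$ and $d_E=\mu/B$, the periodic solution of a $Z$-system, $Z=H$ or $E$,
has oriented coordinate $d_Z$ at its first line and $-d_Z$ at its second.
Let $\zeta^0,\zeta^1,\zeta^2$ be the periodic solutions for $[0,\ell-1]$, $[0,\ell]$, $[1,\ell]$.
Apply (\ref{eq:vector}) to $\zeta^1-\zeta^0$ and to $\zeta^2-\zeta^1$, with $u_0=u_1=d=d_H+d_E$.
It shows that $\zeta^2-\zeta^0$ has $Y$-component $(2d/\theta)(1+O(\ee))$ at all times.
But $\zeta^2$ is a time shift of $e^{\ri\Theta}\zeta^0$, so by (\ref{eq:position})
the mean of this component is $\ee\nu(1+O(\ee))$. Therefore
\begin{equation}
\mu>0 \;,\qquad d\asymp\ee \;,\qquad d_H=dB/(A+B)\ge\ee B \;.
\label{eq:d}
\end{equation}

It remains to relate the two lines of one system.
Number their active times so that equal indices are less than $q$ steps apart.
Let $e,e'$ be the linear parts of their oriented coordinates at the active times with index zero,
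both expressed as functionals at the time of the first.
Let $\mathcal R$ be the linear part of the reversal.
Then $e'=-e\mathcal RT^i$ for some integer $i$, $\mathcal RT=T^{-1}\mathcal R$ and $\det\mathcal R=-1$. Hence
\[
e'\wedge e'T=-e\wedge eT^{-1}=e\wedge eT \;.
\]
So $e$ and $e'$ lie on the same invariant conic, and $e'=\pm eT^\rho$ for a real $\rho$.
For an $H$-system,
\[
eT^\rho=\cosh(\lambda\rho)\,e+\frac{\sinh\lambda\rho}{\sinh\lambda}\,e\big(T-\tfrac12\tr T\cdot I\big) \;.
\]
For an $E$-system the same holds with $\cos$, $\sin$ and $\omega$,
and we may take the plus sign and $|\omega\rho|\le\pi$.
Now $e'=e+(0,2)+O(\ee)$ for $H$, and $e'=e-(0,2)+O(\ee)$ for $E$.
Comparing coefficients by (\ref{eq:e}), we find that the sign is plus in both cases and that
\begin{equation}
\rho_H\asymp\ee^{-1} \;,\qquad -\rho_E\asymp\ee^{-1} \;.
\label{eq:rho}
\end{equation}
Thus if the first oriented coordinate of a solution is $d_Z+e(T^mu)$ at its $m$th active time,
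then the second is exactly $-d_Z+e(T^{m+\rho_Z}u)$.

Suppose we switch systems between the active times $m$ and $m+1$ of a line.
Record the pair $(\xi_m,\xi_{m+1})$ if the line is added, and $(\xi_{m+1},\xi_m)$ if it is deleted.
By the last formula, successive records $P,P',P''$ satisfy the equations (\ref{eq:loop}),
where $t-\rho_E$ and $t'-\rho_H$ are the numbers of periods spent in the $E$-system and the $H$-system.
A record lies in $\cC$ when the oriented coordinate increases through zero at the switch.

{\bf Step 4:}~~{\em Show that the chains of Lemma \ref{le:layer} are admissible.}\\
Assume $m_*>0$ and take one of these chains.
By part (1) of the lemma and (\ref{eq:rho}), the integers $t-\rho_E$ and $t'-\rho_H$ are at least $1/(C\ee)$.
So the switches occur in the order (\ref{eq:sequence}), and the chain defines a sequence $\zeta_n$.
At each switch the two adjacent solutions agree at $q$ consecutive times.
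Hence $\zeta_n$ and $\zeta_{n+q}$ always belong to a single solution of one system.
Since $|\rho_E|,|\rho_H|=o(\eta^{-3/4})$, part (2) of the lemma covers the whole time spent in each system.

Apply (\ref{eq:vector}) at the first line to the difference between $\zeta_n$ and the current periodic solution.
Here $u_0=O(\ee)$ and $u_1-u_0=O(\eta\ee)$ by (\ref{eq:d}).
So $\zeta_n$ also satisfies (\ref{eq:position}).
It therefore lies beyond the lines with $|\varphi_j|<\theta-C\ee$ and beyond no other line with $|\varphi_j|>\theta+C\ee$,
where indices describing the same line are identified.
Thus there is a constant $K_0$ such that $\sigma_j(\zeta_n)$ has the sign required by the current interval
whenever $j$ is more than $K_0$ from both of its ends.

Now apply (\ref{eq:vector}) to $\zeta_{n+q}-\zeta_n$.
Here $u_0=v>0$ and $u_1-u_0=O(\eta v)$, so this vector is $(v/\theta)\big((1,0)+O(\ee^{1/2})\big)$.
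By (\ref{eq:e}), the oriented coordinate of every line within $K_0+2$ of an end
increases strictly from each active time to the next.
A line within $K_0$ of an end is switched at that end within $K_0+2$ loops before or after the present time.
It stays within $K_0+2$ of that end meanwhile, and its oriented coordinate passes through zero at the switch.
So it too has the required sign.

Consequently $\zeta_n$ is a true orbit, except possibly during the first and last $K_0+2$ loops.
It stays within $O(\ee^4)$ of the unit circle, where the normal form is valid.

{\bf Step 5:}~~{\em Bound the splitting and conclude.}\\
Suppose $m_*<\exp(-q^{1/10})$, and let $t$ attain the minimum, so that $|t-t_0|\le1$.
Put $n_H=\lceil q^{1/10}/(2\lambda)\rceil$.
Consider the itinerary with $n_H$ periods of $[0,\ell-1]$, then $t-\rho_E$ periods of $[0,\ell]$,
then $n_H$ periods of $[1,\ell]$.
It need not be admissible, but it determines a word of slopes of $g$.

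Take the tangent vector $(\delta s,\delta V)=(1,0)$ at the first switch.
At the start of the itinerary it has size $O(e^{-\lambda n_H})$.
By (\ref{eq:msmall}) and (\ref{eq:dE}), at the second switch $\delta s'=O(1)$ and $\delta V'=O(m_*)$.
By (\ref{eq:dH}) with $t'=n_H$, at the end it has size $O(\lambda^{-1}\exp(-\frac12q^{1/10}))$.
In view of (\ref{eq:AB}), for large $q$ the word has a pulse of height $\exp(\frac13q^{1/10})$ at $k$.

The word is determined by the type and the integers $q,p,\ell,t-\rho_E,n_H$.
By (\ref{eq:AB}), for each large $q$ there are at most $\exp(2q^{1/20})$ such words,
each of length at most $\exp(q^{1/20})$.
Lemma \ref{le:wegner} places $k$ in one of $C\exp(5q^{1/20})$ intervals of length $\exp(-\frac23q^{1/10})$.
So, outside a negligible set of $k$, we have $m_*\ge\exp(-q^{1/10})$ at every resonance from Step 1 with $q$ large.

Fix such a $k$ for which Theorem \ref{th:gap} also holds.
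By Lemma \ref{le:layer}, (\ref{eq:AB}), (\ref{eq:d}) and Step 4,
there is a set $W_q$ of area at least $\exp(-3q^{1/10})$, within $O(q^{-4/3})$ of the boundary of the island,
whose orbits follow at least $\lfloor L/2\rfloor$ loops, where $L\asymp q^{1/2}$.
By parts (1) and (3) of the lemma, almost every point of $W_q$ satisfies
\[
\|Df_k^n\|\ge\exp(q^{1/2}/C) \quad\text{for some } n\le\exp(2q^{1/10}) \;.
\]
Summing (\ref{eq:gap}) over these $n$ gives
\[
{\rm area}\big(W_q\cap\{\chi=0\}\big)\le C\exp\big(4q^{1/10}-q^{1/6}/C\big) \;.
\]
For large $q$ this is less than the area of $W_q$.
Hence $\chi>0$ on a subset of $W_q$ of positive area, and $q$ can be taken arbitrarily large.
\qed

\end{document}
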